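\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbb{E}}
\newcommand\Fin{\mathcal{O}}
\newcommand\eps{\varepsilon}
\newcommand\st{\operatorname{st}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\unf{{\operatorname{unf}}}
\newcommand\str{{\operatorname{str}}}

\begin{document}

\title{Spherical sets are measurably Ramsey}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite set $X$ is Ramsey if every colouring of $\R^n$ with a given number of colours contains a monochromatic congruent copy of $X$ once $n$ is large. The long-standing conjecture that every finite subset of a sphere is Ramsey was recently disproved, by a colouring built from a non-measurable function.

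We prove that the conjecture is true for Lebesgue measurable colourings. In fact, if $X$ lies on a sphere, then the largest density of a measurable subset of $\R^n$ with no congruent copy of $X$ tends to zero as $n \to \infty$. The proof replaces the set by a nilsequence, and uses a counting lemma whose main term is the same at all scales. The main new ingredient is a regularity lemma that does not deteriorate with the dimension.
\end{abstract}

\maketitle

\section{Introduction}

A finite set $X \subset \R^m$ is \emph{spherical} if it lies on a sphere. It is \emph{Ramsey} if for every $r$ there is an $n$ such that every $r$-colouring of $\R^n$ contains a monochromatic congruent copy of $X$. Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus \cite{egmrss} showed that Ramsey sets are spherical, and the converse became the central conjecture of Euclidean Ramsey theory (see Graham \cite{graham}). It was proved for simplices by Frankl and R\"odl \cite{fr}, and for sets with a soluble transitive symmetry group by K\v{r}\'{\i}\v{z} \cite{kriz}.

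The conjecture is now known to be false. P\'alv\"olgyi \cite{palvolgyi} presented seven points on a circle that are not Ramsey, a construction that he credits to ChatGPT. A preprint of OpenAI \cite{openai} characterises the Ramsey sets by an algebraic condition over the field generated by their coordinates. However, the colouring in \cite{palvolgyi} comes from a non-zero derivation of $\R$, which is not measurable, whereas the colourings that exclude non-spherical sets are unions of spherical shells. This leaves the following form of the problem. Call $X$ \emph{measurably Ramsey} if it has the Ramsey property for colourings with Lebesgue measurable colour classes.

\begin{conjecture}[Spherical conjecture, measurable form]\label{conj}
Every finite spherical set is measurably Ramsey.
\end{conjecture}

We prove this conjecture, together with its density version. Recall that the upper Banach density of a measurable set $A \subset \R^n$ is
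$$ \limsup_{L \to \infty} \sup_{x \in \R^n} L^{-n} |A \cap (x+[0,L]^n)|. $$

\begin{theorem}[Main theorem]\label{main}
For a finite non-empty set $X \subset \R^m$, the following are equivalent.
\begin{enumerate}
\item[(i)] $X$ is spherical.
\item[(ii)] $X$ is measurably Ramsey.
\item[(iii)] For every $\delta>0$ there is an $n_0$ such that, for $n \geq n_0$, every measurable $A \subset \R^n$ of upper Banach density greater than $\delta$ contains a congruent copy of $\lambda X$ for every $\lambda>0$.
\end{enumerate}
\end{theorem}

To our knowledge, (ii) was previously known only for sets that are Ramsey in the ordinary sense. Property (iii) was known for simplices and their products \cite{fr}; see \cite{gl} for counting results on spheres. The density theorems of Bourgain \cite{bourgain} and Lyall and Magyar \cite{lm} treat the same configurations in a fixed dimension, but only for $\lambda$ beyond a threshold depending on $A$.

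For the heptagon of \cite{palvolgyi}, the number of colours needed to avoid monochromatic copies in $\R^n$ is bounded in $n$, while by Theorem \ref{main} the number of measurable colours needed tends to infinity. For a pair of points, in contrast, Davies \cite{davies} has shown that the two numbers agree when $n \geq 4$. The theorem also says something about arbitrary colourings. Applying it to the closures of the colour classes, we find a dimension, depending only on $r$ and the spherical set $X$, in which every $r$-colouring has a class containing arbitrarily accurate approximate copies of $X$.

Our starting point is Tao's proof of cancellation for the multilinear Hilbert transform \cite{tao}. There the arithmetic regularity lemma of Green and Tao \cite{gt-reg} replaces the inputs of a real-variable multilinear form by nilsequences. The counting lemma then gives a main term that does not depend on the size or sign of the configuration being counted, and so is annihilated by an odd kernel. We use the same insensitivity to size for a different purpose: it carries a lower bound from small copies of $X$ to copies of the prescribed size. Higher order Fourier analysis has also been applied to spherical configurations over finite fields, in the series of papers of Sun that includes \cite{sun}.

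In outline, the argument runs as follows. On an affine subspace of bounded dimension, the inverse theorem for the Gowers norms splits $1_A$ into a limit of nilsequences and a part that does not affect the number of copies of $X$. This is not enough, because we must let the dimension grow. We therefore glue the nilsequences on the different subspaces into nilsequences on a whole high-dimensional sphere. The gluing rests on a dimension-free test for a real function to be within $O(1)$ of a polynomial. The counting lemma then expresses the number of copies of $bX$ on this sphere as the average of a continuous function, independent of $b$, of finitely many polynomials of bounded variance evaluated at the vertices. For small $b$ the density Hales--Jewett theorem bounds this average from below. Finally, for any given $b$, we find a positive proportion of copies of $bX$ on which these polynomials are almost constant. Such copies behave as though they were small.

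\subsection{Notation}

Spheres, tori and nilmanifolds carry their invariant probability measures, and the measure on a sphere is denoted by $\sigma$. We write $V_d$ for the space of linear isometries $U: \R^d \to \R^n$, with its rotation-invariant probability measure. The norm $\|\cdot\|$ is the $L^2$ norm. The notation $O_s(Y)$ denotes a quantity bounded by $C_s Y$, and $o_{d \to \infty}(1)$ denotes a quantity that tends to zero as $d \to \infty$, at a rate depending only on parameters already fixed. The Gowers norms of a bounded, compactly supported real function on $\R^d$ are given for $s \geq 2$ by
$$ \|\phi\|_{U^s}^{2^s} := \int \prod_{\omega \in \{0,1\}^s} \phi(y + \omega \cdot z)\ dy\, dz, \qquad \omega \cdot z := \omega_1 z_1 + \dots + \omega_s z_s. $$

\section{Initial reductions}

Write $X = \{x_1,\dots,x_k\}$. Clearly (iii) implies (ii). That (ii) implies (i) is the argument of \cite{egmrss}, which we recall. If $X$ is not spherical, there are reals $c_i$ with $\sum c_i = 0$, $\sum c_i x_i = 0$ and $\sum c_i |x_i|^2 = 1/2$. Every congruent copy $(x'_i)$ then has $\sum c_i(|x'_i|^2 - |x'_1|^2) = 1/2$. So no copy is monochromatic when $y$ is coloured by $(\lfloor 2k c_i |y|^2 \rfloor \bmod 2k)_{i \leq k}$.

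For bounded functions on a torus $\T = \R^n/L\Z^n$, set
$$ \Lambda(f_1,\dots,f_k) := \int_\T \int_{V_m} \prod_{i=1}^k f_i(x+Ux_i)\ dU\, dx $$
and $\Lambda(f) := \Lambda(f,\dots,f)$. The remaining implication follows from a counting statement.

\begin{theorem}[Counting version]\label{main-2}
Let $X$ be spherical and $\delta>0$. There are $n_0$ and $c>0$, depending only on $X$ and $\delta$, such that $\Lambda(f) \geq c$ whenever $n \geq n_0$, $L>0$, and $f: \R^n/L\Z^n \to [0,1]$ is measurable with mean at least $\delta$.
\end{theorem}

To deduce (iii), rescale $A$ so that $\lambda=1$. Choose a large cube in which $A$ has density at least $\delta$ even after we delete the points within distance $\operatorname{diam} X$ of the boundary. Extend what remains periodically and apply Theorem \ref{main-2}. The resulting copy of $X$ lies in a single cube, so a translate of it lies in $A$.

In proving Theorem \ref{main-2} we may translate and rescale $X$, increase $m$, and add points to $X$ on its sphere. So we assume that $X \subset S^{m-1}$ and $k \geq 3$. If the theorem fails, there is a sequence of Borel counterexamples with $n \to \infty$ and $\Lambda(f) \to 0$. We take their ultraproduct.

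From now on $n$ is an infinite hyperinteger, and $\T$, $V_d$ and $S := S^{n-1}$ are internal spaces. Auxiliary dimensions and degrees such as $d,s,\ell$ remain standard. Internal functions are ultraproducts of Borel functions. Fixed spheres, balls and intervals are replaced by their nonstandard extensions, and all these spaces carry Loeb measure. We write $\Fin$ for the finite hyperreals, and omit the standard part $\st$ when evaluating or integrating bounded functions. Our task is to show that $\Lambda(f)>0$ for every measurable $f: \T \to [0,1]$ of positive mean.

We freely use Keisler's Fubini theorem \cite{keisler}, and the fact that a bounded measurable function agrees almost everywhere with an internal one. Some events below involve a quantifier over the coefficients of a polynomial. These are measurable: by countable saturation, projection commutes with the Suslin operation on decreasing schemes of internal sets; projections of Borel sets are Lebesgue measurable; and the Suslin operation preserves Loeb measurability.

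A \emph{nilmanifold} is a standard quotient $G/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice. A \emph{rational subgroup} is a closed connected subgroup $H$ in which $H \cap \Gamma$ is cocompact. A \emph{character} of $H$ will mean a continuous homomorphism $H \to \R$ that is rational on $H \cap \Gamma$. The kernel of a character is a rational subgroup, and every proper rational subgroup lies in the kernel of a non-zero character. There are only countably many nilmanifolds up to isomorphism, each with countably many rational subgroups and characters. See \cite[Chapter 5]{cg} for these facts.

\begin{definition}[Structured functions]
Let $M$ be a sphere (possibly $S$), a standard ball, or the product of a sphere and an interval. A \emph{polynomial} on $M$ is an internal polynomial function of standard degree, with arbitrary hyperreal coefficients. It is \emph{tame} if its internal $L^2$ norm is finite. A map $g: M \to {}^*G$ is polynomial, or tame, if $\log g$ is.

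A \emph{nilsequence} on $M$ is a function $F(g\Gamma)$ with $g$ polynomial and $F: G/\Gamma \to \R$ standard and continuous. A bounded measurable function on $M$ is \emph{structured} if it is an $L^2$ limit of nilsequences, and \emph{uniform} if it is orthogonal to all nilsequences. A bounded function on $\Fin^d$ is structured, or uniform, if it is so on every standard ball.
\end{definition}

Nilsequences form an algebra, so the structured functions are the bounded functions measurable with respect to the $\sigma$-algebra that they generate. Conditional expectation thus gives a unique splitting $\phi = \phi_\str + \phi_\unf$, and $\phi_\str$ takes values in $[0,1]$ if $\phi$ does. Indicators of balls are structured, so the splittings on different balls are compatible and define a splitting on $\Fin^d$.

Let $I := [0,3]$. Call a hyperreal $b$ a \emph{scale} if $0 < \st b < 1$. For such $b$ define
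$$ y_i^b := (\sqrt{1-b^2}, bx_i) \in S^m, \qquad \Lambda^b(\phi) := \int_{V_{m+1}} \prod_{i=1}^k \phi(Uy_i^b)\ dU, $$
so that $\Lambda^b$ counts copies of $bX$ in $S$. The proof has three parts.

\begin{proposition}[Structure on subspaces]\label{slices}
Let $f: \T \to [0,1]$ be measurable. There is a measurable $h: \T \to [0,1]$ with $\int h = \int f$ and $\Lambda(h) = \Lambda(f)$ such that $y \mapsto h(x+Uy)$ is structured on $\Fin^d$ for every $d \geq 2$ and almost every $(x,U) \in \T \times V_d$.
\end{proposition}

\begin{proposition}[Regularity lemma]\label{regularity}
Let $h: {}^*\R^n \to [0,1]$ be such that $h(tu)$ is measurable on $S \times I$. Suppose that $h \circ U$ is structured on $\Fin^d$ for every $d \geq 2$ and almost every $U \in V_d$. Then $u \mapsto h(tu)$ is structured on $S$ for almost every $t \in I$.
\end{proposition}

\begin{proposition}[Recurrence at every scale]\label{recurrence}
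If $h: S \to [0,1]$ is structured and has positive mean, then $\Lambda^b(h)>0$ for every scale $b$.
\end{proposition}

These propositions imply Theorem \ref{main-2}. Indeed, take $h$ from Proposition \ref{slices}, and put $h_{x,t}(u) := h(x+tu)$. Since $t y_i^{1/t} = (\sqrt{t^2-1},x_i)$, translation invariance gives
$$ \Lambda(f) = \Lambda(h) = \int_\T \int_2^3 \Lambda^{1/t}(h_{x,t})\ dt\, dx. $$
By Proposition \ref{regularity}, almost every $h_{x,t}$ is structured. Its mean is positive on a set of $(x,t)$ of positive measure, and so $\Lambda(f)>0$ by Proposition \ref{recurrence}.

After some preparation, we prove the three propositions in Sections \ref{slice-sec}, \ref{reg-sec} and \ref{count-sec}.

\section{Polynomials and equidistribution}

Let $\nu$ be a large standard dimension, or $n$. Write $\phi_\ell$ for the component of degree $\ell$ in the spherical harmonic expansion of a function on $S^{\nu-1}$. We extend harmonics homogeneously to $\R^\nu$. Let $A_\rho \phi(u)$ be the average of $\phi$ over $\{u' : u \cdot u' = \rho\}$. The Funk--Hecke and Laplace formulae give
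\begin{equation}\label{funk}
\langle A_\rho \phi, \phi' \rangle = \sum_\ell C_\ell^\nu(\rho) \langle \phi_\ell, \phi'_\ell \rangle, \qquad C^\nu_\ell(\rho) = \E \big(\rho + i \sqrt{1-\rho^2}\, \xi\big)^\ell,
\end{equation}
where $\xi$ is a coordinate of a random point of $S^{\nu-2}$. As $\xi \to 0$ in probability,
\begin{equation}\label{gegen}
C_\ell^\nu(\rho) = \rho^\ell + o_{\nu \to \infty}(1).
\end{equation}
This is uniform in $\ell$ and $\rho$ when $\rho$ stays in a compact subset of $(-1,1)$, and uniform in $\rho \in [-1,1]$ when $\ell$ is fixed. We also have the hypercontractive bound \cite{beckner}
\begin{equation}\label{hyper}
\|p\|_{L^4} = O_s(\|p\|) \qquad (\deg p \leq s),
\end{equation}
uniformly in $\nu$. Hence tame polynomials form an algebra, and tame maps form a group. By Markov's inequality, a tame polynomial on $S$ is finite almost everywhere, and is tame on almost every great subsphere of standard dimension.

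It is convenient to compare frames with Gaussian matrices. Let $W$ be a $\nu \times d$ matrix with independent $N(0,1/\nu)$ entries. Then $U = W(W^TW)^{-1/2}$ is a uniformly distributed isometry, independent of $W^TW$. Let $Y$ be a harmonic of degree $\ell$, let $y \in S^{d-1}$, and put $v = (W^TW)^{1/2} y$. By \eqref{funk} and \eqref{gegen},
\begin{equation}\label{gauss}
\begin{split}
\E |Y(Wy) - Y(Uy)|^2 &= \|Y\|^2\, \E\big( |v|^{2\ell} + 1 - 2|v|^\ell C_\ell^\nu(y \cdot v/|v|) \big) \\
&= o_{\nu \to \infty}(1) \|Y\|^2.
\end{split}
\end{equation}

\begin{lemma}[Anticoncentration]\label{anti}
\leavevmode
\begin{enumerate}
\item[(i)] Let $p(U) = \sum_i p_i(Uy_i)$ be a finite sum, with $p_i$ tame on $S$ and $y_i \in S^{d-1}$. If $\|p\|$ is not infinitesimal, then $p(U)$ is not infinitesimal for almost every $U \in V_d$.
\item[(ii)] Given $s$ and $\alpha>0$, there is $c>0$ such that $\sigma(|p| < c\|p\|) \leq \alpha$ for all large $d$ and all polynomials $p$ on $S^{d-1}$ of degree at most $s$.
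\end{enumerate}
\end{lemma}

\begin{proof}
The Carbery--Wright inequality \cite{cw} says that a non-zero polynomial $P$ of degree at most $s$ in any number of Gaussian variables obeys $|P| \leq \eps \|P\|$ with probability $O_s(\eps^{1/s})$. Expand into harmonics and apply \eqref{gauss}, with $\nu = n$ for (i), and with $\nu=d$ and a single column for (ii).
\end{proof}

In particular, a polynomial on $S$ that is not tame is infinite almost everywhere. The same holds on $S^{d-1}$ for $d \geq 2$, since $\st(p/\|p\|)$ is then a non-zero standard polynomial.

Next we need a continuous relative of the equidistribution theorem in \cite{gt-orbit}. The proof uses the familiar fact (see \cite{shah}) that the limit of a rapidly moving curve is invariant in the direction of motion.

\begin{lemma}[Equidistribution]\label{equi}
Let $J$ be a compact interval, and let $g: J \to {}^*G$ be such that $\log g$ is a polynomial or trigonometric polynomial of standard degree. Suppose that $\chi \circ g$ has infinite oscillation for every non-zero character $\chi$ of $G$. Then for every standard continuous $F$,
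$$ \int_J F(t,g(t)\Gamma)\ dt = \int_J \int_{G/\Gamma} F(t,z)\ dz\, dt. $$
\end{lemma}

\begin{proof}
We induct on $\dim G$, the trivial group being clear. Write the left-hand side as a standard integral $\int \int F(t,z)\, d\mu_t(z)\, dt$ with probability measures $\mu_t$. By induction, for almost every $t$, the measure $\mu_t$ projects to Haar measure on $G/N\Gamma$ for every non-trivial rational normal subgroup $N$.

The velocity $g'(t)g(t)^{-1}$ is a (trigonometric) polynomial whose supremum norm $K$ is infinite. Let $\xi(t)$ be the standard part of $g'(t)g(t)^{-1}/K$; it has finitely many zeros. For smooth $F$, integrate $K^{-1} \frac{d}{dt} F(t,g(t)\Gamma)$ over $J$. This gives $\int \int \xi(t) F\, d\mu_t\, dt = 0$, where $\xi(t)$ acts as a vector field on $G/\Gamma$. Thus for almost every $t$, the measure $\mu_t$ is invariant under $\exp(\R\xi)$, where $\xi := \xi(t) \neq 0$. Fix such a $t$.

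Let $\mathfrak n$ be the smallest rational subspace containing $\Ad(G)\xi$. It is invariant under $\Ad(\Gamma)$, and $\Gamma$ is Zariski dense, so $N := \exp \mathfrak n$ is a non-trivial rational normal subgroup. Consider the $x \in G$ for which $\Ad(x^{-1})\xi$ lies in a proper rational subspace of $\mathfrak n$. They form a countable union of proper algebraic sets, invariant under right multiplication by $\Gamma$ and by the centre. Since $\mu_t$ projects to Haar measure modulo the centre, their image in $G/\Gamma$ is $\mu_t$-null.

Leon Green's theorem \cite{agh} says that a one-parameter subgroup acts uniquely ergodically on a nilmanifold if no non-zero character vanishes on it. So for all remaining $x$, the orbit
$$ \exp(\tau\xi) x\Gamma = x \exp(\tau \Ad(x^{-1})\xi)\Gamma $$
equidistributes in $xN\Gamma/\Gamma$. Hence $\mu_t$ is $N$-invariant. As it projects to Haar measure on $G/N\Gamma$, it is Haar measure.
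\end{proof}

\section{Applying the inverse theorem on subspaces}\label{slice-sec}

We first transfer the inverse theorem from the integers to the reals. The device used here is from \cite[Appendix C]{gtz}; compare \cite{tao-blog}.

\begin{lemma}\label{inverse}
If $\phi$ is uniform on $\Fin^d$, then $\|\phi 1_B\|_{U^s} = 0$ for every standard ball $B$ and every $s \geq 2$. Conversely, a bounded function on $\Fin$ with bounded support is uniform if all its Gowers norms vanish.
\end{lemma}

\begin{proof}
The inverse theorem of Green, Tao and Ziegler \cite{gtz} (see also \cite{lss}) states the following. Given $s$ and $\delta>0$, there are $c>0$ and a finite list of nilmanifolds such that any $1$-bounded function on a discrete interval, of normalised $U^s$ norm at least $\delta$, has correlation at least $c$ with some $F(a^j x\Gamma)$. Here $G/\Gamma$ is on the list, $a,x \in G$, and $F$ has Lipschitz norm at most $1/c$.

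Suppose that $\|\phi 1_B\|_{U^s}>0$. After an affine change of variable, $B \subset (0,1)^d$. Represent $\phi 1_B$ by an internally continuous function $\phi'$. Choose a hyperinteger $K$ so large that $\phi'$ varies infinitesimally on cubes of side $1/K$. The map $\lambda(j) = \sum_i j_i (2K)^{i-1}$ is a Freiman isomorphism of order two from $\{0,\dots,K-1\}^d$ onto a subset of $[0,(2K)^d)$, so it preserves parallelepipeds. Push $\phi'(j/K)$ forward by $\lambda$ and apply the inverse theorem. We obtain a standard $F$ such that $\E_j \phi'(j/K) F(p(j)\Gamma)$ is not infinitesimal, where $p(j) = a^{\lambda(j)} x$.

Let $P$ be the group of polynomial maps $\R^d \to G$ adapted to the lower central series, and $P_\Gamma$ the lattice of those mapping $\Z^d$ into $\Gamma$. Translations $\tau_z$ act unipotently on $P$, so $\tilde G := \R^d \ltimes P$ is nilpotent, with lattice $\tilde\Gamma := \Z^d \ltimes P_\Gamma$. Take a continuous $\beta$ of integral one, compactly supported in $(0,1)^d$. The formula
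$$ \tilde F(\tau_z p' \tilde\Gamma) := \beta(z) F(p'(0)\Gamma) \qquad (z \in [0,1)^d,\ p' \in P) $$
defines a continuous function on $\tilde G/\tilde\Gamma$. Then
$$ \tilde F(\tau_{Ky}\, p \tilde\Gamma) = \beta(\{Ky\}) F(p(\lfloor Ky \rfloor)\Gamma) $$
is a nilsequence in $y$ that correlates with $\phi 1_B$. So $\phi$ is not uniform.

For the converse we use \cite[Appendix G]{gtz-4}: correlation with a Lipschitz polynomial nilsequence of degree less than $s$ on a discrete interval forces a lower bound on the $U^s$ norm of a $1$-bounded function. The bound depends only on the correlation, the filtered nilmanifold and the Lipschitz norm. If $\log g$ has degree at most $D$, then $j \mapsto g(j/K)$ is adapted to the filtration that repeats each term of the lower central series $D$ times. So the claim follows on approximating $F$ by Lipschitz functions and taking Riemann sums as above.
\end{proof}

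Consequently, if $\phi$ is uniform, $s \geq 2$, and $w$ is standard, integrable and compactly supported, then
\begin{equation}\label{weighted}
\int w(y,z) \prod_{\omega \in \{0,1\}^s} \phi(y + \omega \cdot z)\ dy\, dz = 0.
\end{equation}
To see this, approximate $w$ by a test function, truncate $\phi$ to a large ball, and expand $w$ into plane waves. Each wave can be absorbed into the factors with $|\omega| \leq 1$, and the Gowers--Cauchy--Schwarz inequality applies.

\begin{lemma}[Restriction to lines]\label{restrict}
Let $d \geq 2$. If $\phi$ is structured, or uniform, on $\Fin^d$, then so is $t \mapsto \phi(y+tr)$ for almost every $(y,r) \in \Fin^d \times S^{d-1}$.
\end{lemma}

\begin{proof}
The structured case follows from Fubini's theorem. Let $\phi$ be uniform, let $\phi' = \phi 1_B$, and let $w(y,v) \geq 0$ be a test function supported where $v \neq 0$. The integral of $w(y,v) \|t \mapsto \phi'(y+tv)\|_{U^s}^{2^s}$ equals the integral, over a bounded set of $(t,z) \in \Fin^{1+s}$, of
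$$ \int w(y,v) \prod_\omega \phi'(y + c_\omega v)\ dy\, dv, \qquad c_\omega := t + \omega \cdot z. $$
For almost every $(t,z)$ the $c_\omega$ have distinct standard parts. Expand $w$ into plane waves and absorb each into two of the factors. The usual repeated Cauchy--Schwarz argument (as in \cite[Lemma 11.4]{tao-vu}) bounds the result by a finite multiple of $\|\phi'\|_{U^{2^s-1}} = 0$. So all Gowers norms of $\phi'$ vanish on almost every line. Apply Lemma \ref{inverse} and let $B$ grow.
\end{proof}

\begin{lemma}\label{decomp}
Every measurable $f: \T \to [0,1]$ can be written as $h + f_\unf$, with $0 \leq h \leq 1$, so that $h(x+U\cdot)$ is structured and $f_\unf(x+U\cdot)$ is uniform on $\Fin^d$, for every $d \geq 2$ and almost every $(x,U)$.
\end{lemma}

\begin{proof}
On $\T \times S \times [-R,R]$, consider the functions $F(g_{x,u}(t)\Gamma)$, where $g_{x,u}$ is a polynomial map of bounded degree depending internally on $(x,u)$. Let $h_1(x,u,t)$ be the conditional expectation of $f(x+tu)$ on the $\sigma$-algebra that they generate. Then $h_1(x,u,\cdot)$ is structured for almost every $(x,u)$.

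The remainder is uniform for almost every $(x,u)$. Otherwise, by countability, its correlation with some $F(g\Gamma)$ would exceed a fixed $c>0$ on an internal set of $(x,u)$ of positive measure, with $G/\Gamma$, $F$ and $\deg g$ fixed. Taking the first suitable $g$ in an internal enumeration of the maps with hyperrational coefficients gives an internal family $g_{x,u}$. This contradicts the definition of $h_1$.

By uniqueness of the splitting, $h_1$ is consistently defined for almost all $t \in \Fin$, and $h_1(x+t'u,u,t) = h_1(x,u,t+t')$ almost everywhere. Thus $h_1(x-tu,u,t)$ is essentially independent of $t$, and $h_1(x,u,t) = h'(x+tu,u)$ for a measurable $h'$.

Now put $\phi = f(x+U\cdot)$. By Lemma \ref{restrict} and uniqueness on lines, for almost every $(x,U)$ we have
\begin{equation}\label{agree}
\phi_\str(y) = h'(x+Uy,Ur) \quad \text{for almost every } (y,r) \in \Fin^d \times S^{d-1}.
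\end{equation}
The left-hand side does not involve $r$. Taking $d=2$, we get $h'(x,u) = h'(x,u')$ for almost every $x$ and almost every orthonormal pair $u,u'$. By \eqref{funk} and \eqref{gegen} with $\rho=0$, the function $h'(x,\cdot)$ has variance zero. So $h'(x,u) = h(x)$ almost everywhere, and \eqref{agree} gives the lemma.
\end{proof}

Clearly $\int f_\unf = 0$. By multilinearity and relabelling, Proposition \ref{slices} now reduces to the following generalised von Neumann theorem.

\begin{lemma}
If $f_1,\dots,f_{k-1}$ are bounded, then $\Lambda(f_1,\dots,f_{k-1},f_\unf) = 0$.
\end{lemma}

\begin{proof}
Put $s = k-1$, and let $d \geq \max(m,2s)$ be a power of two. Below, $(x,U)$ is a random element of $\T \times V_d$. For probability measures $Q_j$ on $\R^d$, define the box norm
$$ \|f_\unf\|_{Q_1,\dots,Q_s}^{2^s} := \E \prod_{\omega \in \{0,1\}^s} f_\unf\Big(x + U \sum_j z_j^{\omega_j}\Big), $$
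where the $z_j^0,z_j^1$ are independent with law $Q_j$. Let $[r]$ be the uniform measure on the segment from $-r$ to $r$. A \emph{progression} is a convolution of finitely many such measures, their number being its rank.

We use the Bessel inequality of Tao and Ziegler \cite[Theorem 1.24]{tz} in the following form. Let $(Q_j)_{j \leq s}$ be a random tuple of progressions of bounded rank, and $(Q'_j)$ an independent copy. Then
\begin{equation}\label{bessel}
\E \|f_\unf\|_{(Q_j)_j} \geq \delta \quad \Longrightarrow \quad \E \|f_\unf\|_{(\eps Q_i * \eps Q'_j)_{i,j}} \geq \eps.
\end{equation}
Here $\eps Q$ denotes a dilate, and $\eps>0$ depends only on $\delta$, $s$ and the rank. In \cite{tz} this is stated for $1$-bounded functions, measure-preserving actions of countable abelian groups, and finite families of discrete progressions, uniformly in their number and lengths. To get \eqref{bessel}, apply it to the action $(x,U) \mapsto (x+Uy,U)$ of $\Q^d$ in each factor of the ultraproduct, and pass to the limit using the $L^2$ continuity of translations.

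Suppose that the lemma fails. Place $X$ in $\C^{d/2}$ so that the $j$th coordinate of $x_k - x_j$ is non-zero for each $j \leq s$. For $\theta \in [0,2\pi]^s$, let $R_\theta$ be the isometry that, for each $j$, rotates the $j$th coordinate by $\theta_j$ about the $j$th coordinate of $x_j$. We may replace $X$ by $R_\theta X$ in $\Lambda$ and average in $\theta$. Since $R_\theta x_j$ does not depend on $\theta_j$, applying Cauchy--Schwarz in each $\theta_j$ and translating $x$ gives
$$ \E \prod_\omega f_\unf(x + U(\omega \cdot z)) > 0. $$
Here the $z_j$ are independent random chords of fixed circles in mutually orthogonal planes.

By rotation invariance we may replace $z_j$ by $|z_j| r_j$, for any orthonormal $r_1,\dots,r_s$. The law of $|z_j|$ is absolutely continuous. So adding to it the difference of two independent uniform elements of $[-\eta,\eta]$ changes this law by $o_{\eta \to 0}(1)$ in total variation. Conditioning on the $|z_j|$ and using the Gowers--Cauchy--Schwarz inequality, we find a standard $\eta>0$ with
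$$ \|f_\unf\|_{\eta[r_1],\dots,\eta[r_s]} > 0. $$
This quantity does not depend on the frame $(r_j)$.

Take the frame at random and apply \eqref{bessel} $\log_2 d$ times. We obtain $\E \|f_\unf\|_{Q_1,\dots,Q_{s'}}^{2^{s'}} > 0$ for some $s' \geq 2$, where each $Q_j$ is a convolution of $d$ segments with independent uniform directions. Almost surely all the $Q_j$ are absolutely continuous. After a further random translation of $x$ by $Uy$, this expectation is an average of integrals \eqref{weighted} with $\phi = f_\unf(x+U\cdot)$. So it vanishes, a contradiction.
\end{proof}

\section{A low degree test}

A \emph{slice} is an internal linear subspace $E$ of ${}^*\R^n$ of standard dimension at least two. We write $S_E := S \cap E$. In this section and the next, $u_1,u_2,\dots$ are the columns of a random orthogonal matrix, and $E_d$ is the span of $u_1,\dots,u_d$.

Fix an internal set $S_0 \subset S$ and an internal function $q: S \to {}^*\R^D$, with $D$ standard. For a polynomial $Q: S_E \to {}^*\R^D$, put
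$$ B(Q) := \{ u \in S_0 \cap E : q(u) - Q(u) \text{ is finite} \}. $$
If $B(Q)$ has positive measure in $S_E$, we call it a \emph{sheet} of $E$. Its \emph{degree} is the least degree of a polynomial defining it. If $Q-Q'$ is tame then $B(Q) = B(Q')$, and otherwise $B(Q) \cap B(Q')$ is null. So the sheets of $E$ are almost disjoint, and there are at most countably many.

\begin{lemma}\label{generic}
Let $u \in E \subset E'$ be a random unit vector and two random slices of given dimensions, with rotation-invariant joint law. Almost surely, $u$ lies in at most one sheet of each slice, and if $u$ lies in a sheet $B$ of $E'$, then $B \cap E$ is a sheet of $E$ of the same degree.
\end{lemma}

\begin{proof}
Condition on $E'$. The first claim holds because the sheets are almost disjoint, and likewise for $E$. For a fixed sheet $B$, the event that $u \in B$ while $B \cap E$ is null in $S_E$ has probability zero, as one sees by conditioning on $E$.

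It remains to consider the degree $\ell$ of $B$, which we may assume to be positive. Write $B = B(Q)$ with $\deg Q = \ell$; then $Q_\ell$ is not tame. On the great circle $r \cos\theta + r' \sin\theta$, the coefficient of $e^{i\ell\theta}$ in $Q$ is $Q_\ell((r-ir')/2)$. A non-zero harmonic polynomial is not divisible by $y \cdot y$, and so does not vanish identically on the complex cone $y \cdot y = 0$. Applying this to $\st(Q_\ell/\|Q_\ell\|)$ and using analyticity, we see that the coefficient is infinite for almost every circle. So the degree almost surely does not drop.
\end{proof}

The next result is a real analogue of the low degree tests of complexity theory. As in \cite{raz-safra}, transitivity of agreement is used to isolate a single polynomial.

\begin{proposition}[Low degree test]\label{test}
Suppose that, with positive probability, $u_1$ lies in a sheet of $E_d$ for every $d \geq 2$. Then there is a polynomial $P$ on $S$ such that $q-P$ is finite on a subset of $S_0$ of positive measure.
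\end{proposition}

\begin{proof}
\emph{Step 1: there are large sheets.} By Lemma \ref{generic}, the sheets through $u_1$ are almost surely restrictions of one another and have a common degree. So we can fix $s$ such that, with positive probability, they all exist and have degree at most $s$. From now on we ignore sheets of larger degree.

The sheet in $E_2$ has positive measure. By Fubini's theorem there is an angle $\theta$, with $\rho := \cos\theta$ obeying $|\st \rho|<1$, such that with some probability $\kappa>0$ all these sheets exist and contain $u_1 \cos\theta + u_2 \sin\theta$. Thus for every $d$,
$$ \E \sum_B \langle A_\rho 1_B, 1_B \rangle \geq \kappa, $$
where $B$ ranges over the sheets of $E_d$ and $A_\rho$ acts on $S_{E_d}$. By \eqref{hyper} and duality, the part of $1_B$ of degree at most $j$ has squared norm $O_j(\sigma(B)^{3/2})$. So \eqref{funk} and \eqref{gegen} give
$$ \langle A_\rho 1_B, 1_B \rangle \leq O_j(\sigma(B)^{3/2}) + (|\rho|^j + o_{d \to \infty}(1)) \sigma(B). $$
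Choose $j$ with $|\rho|^j < \kappa/2$. Using $\sum_B \sigma(B) \leq 1$ and Cauchy--Schwarz, we obtain
\begin{equation}\label{large}
\E \sum_B \sigma(B)^2 \geq \kappa'
\end{equation}
for all large $d$, with $\kappa'>0$ independent of $d$.

\emph{Step 2: selecting one sheet.} Let $u_0 \in S$ be random and independent of the $u_i$, and let $E'_d$ be the span of $u_0,\dots,u_d$. Let $\mathcal E_d$ be the event that $u_0$ and $u_1$ lie in a common sheet of $E'_d$. By Lemma \ref{generic} these events decrease, up to null sets, for $d \geq 1$. Condition on $u_0 \cdot u_1$, which is almost surely infinitesimal. Then $u_0,u_1$ is a random pair with this inner product in a random slice. So \eqref{funk}, \eqref{gegen} and \eqref{large} show that $\mathcal E_d$ has probability at least $\kappa' - o_{d \to \infty}(1)$. Hence $\mathcal E := \bigcap_d \mathcal E_d$ has positive probability.

Given $u_0$, let $S' \subset S_0$ be the set of $u$ such that $u_0$ and $u$ lie in a common sheet of the plane that they span. Apply Lemma \ref{generic} to
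$$ u_0 \in \operatorname{span}(u_0,u) \subset E'_d, $$
with $u$ random in $S_{E_d}$. Almost surely on $\mathcal E$, the only sheet of this plane through $u_0$ is the restriction of the sheet of $E'_d$ through $u_0$. The latter therefore contains almost all of $S' \cap E_d$.

By Fubini's theorem we can now fix $u_0$ and $\beta>0$ with two properties. First, $\sigma(S') \geq \beta$, since $\mathcal E_1$ is the event $u_1 \in S'$. Second, for every $d \geq 2$, with probability at least $\beta$ there is a polynomial $Q$ on $S_{E_d}$ such that
\begin{equation}\label{single}
\deg Q \leq s, \qquad q - Q \text{ is finite almost everywhere on } S' \cap E_d.
\end{equation}

\emph{Step 3: finding the polynomial.} Shrink $S'$ to an internal set of Loeb measure $\alpha>0$ on which $|q|$ is bounded by some hyperreal. Among the polynomials of degree at most $s$ on $S$, let $P$ minimise the internal integral $\int_{S'} \sqrt{1+|q-P|^2}$. A minimiser exists by transfer. The first variation shows that
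$$ \phi := 1_{S'} \frac{q-P}{\sqrt{1+|q-P|^2}} $$
has no harmonics of degree at most $s$. Also $|\phi| \leq 1$.

Let $\phi^E$ be the restriction of $\phi$ to $S_E$, where $E = E_d$, and let $\phi^E_{\leq s}$ be its part of degree at most $s$. For standard $0<\rho<1$, \eqref{funk} and \eqref{gegen} give
$$ \rho^s\, \E \|\phi^E_{\leq s}\|^2 - o_{d \to \infty}(1) \leq \E \langle A_\rho \phi^E, \phi^E \rangle = \langle A_\rho \phi, \phi \rangle \leq \rho^{s+1}. $$
As $\rho$ is arbitrary, $\E \|\phi^E_{\leq s}\|^2 = o_{d \to \infty}(1)$. The same argument with $s=0$, applied to $1_{S'}$ minus its mean, shows that $\sigma(S' \cap E) \to \alpha$ in probability.

By Lemma \ref{anti}(ii), applied to the largest coordinate, there is $c>0$ such that for all large $d$, every vector-valued polynomial $T$ of degree at most $s$ on $S^{d-1}$ has $|T| \geq c\|T\|$ outside a set of measure $\alpha/4$. Fix $d$ large. With probability at least $\beta/2$ we then have \eqref{single} together with
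$$ \sigma(S' \cap E) \geq \alpha/2, \qquad \|\phi^E_{\leq s}\| \leq c\alpha/8. $$
For such $E$, put $T := Q-P$ on $S_E$. If $T$ were not tame, it would be infinite almost everywhere, and so $\phi^E = 1_{S'} T/|T|$ almost everywhere. This would give
$$ \frac{c\alpha}{8} \geq \Big\langle \phi^E, \frac{T}{\|T\|} \Big\rangle = \int_{S' \cap E} \frac{|T|}{\|T\|}\ d\sigma \geq \frac{c\alpha}{4}. $$
So $T$ is tame, and $q-P$ is finite almost everywhere on $S' \cap E$. Averaging over $E$ finishes the proof.
\end{proof}

\section{The regularity lemma}\label{reg-sec}

We now prove Proposition \ref{regularity}. Call a polynomial map on $S \times I$, $S_E \times I$ or $I$ \emph{pointed} if it equals the identity at $t=0$. A \emph{pointed nilsequence} is a function $F(t,g(u,t)\Gamma)$ with $g$ pointed and $F$ standard and continuous. A bounded measurable function on $S \times I$ is \emph{locally structured} if, for every $d \geq 2$, its restriction to $S_{E_d} \times I$ is almost surely an $L^2$ limit of pointed nilsequences. Such functions form an algebra, which contains the bounded $L^2$ limits of pointed nilsequences on $S \times I$.

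The function $h(tu)$ in the proposition is locally structured. Indeed, given a polynomial map $g$ on $\Fin^d$, write $g(0) = a\gamma$ with $a$ finite and $\gamma \in {}^*\Gamma$. We can replace $g$ by $a^{-1} g \gamma^{-1}$, absorb $\st a$ into $F$, and pass to polar coordinates.

Let $\phi(u,t)$ be $h(tu)$ minus its conditional expectation on the $\sigma$-algebra $\mathcal N$ generated by the pointed nilsequences on $S \times I$. Then $\phi$ is locally structured and orthogonal to $L^2(\mathcal N)$. By Fubini's theorem it suffices to prove that $\phi=0$.

We begin with a simple version of the factorisation theorem of \cite{gt-orbit}.

\begin{lemma}\label{factor}
Let $g$ be a pointed polynomial map from $S \times I$ or $S_E \times I$ to ${}^*G$, and let $N$ be a rational normal subgroup. Then $g = a \tilde g$, where $a$ is tame and pointed, $\tilde g$ takes values in a rational subgroup $H \supset N$, and the following holds for almost every $u$: for every non-zero character $\chi$ of $H$ vanishing on $N$, the function $\chi(\tilde g(u,\cdot))$ has infinite oscillation.
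\end{lemma}

\begin{proof}
Choose a factorisation $g = a\tilde g$ with $H \supset N$ of least dimension. Suppose that $p = \chi \circ \tilde g$ is tame for some $\chi$ as above. Choose $\zeta$ with $\chi(\exp\zeta)=1$. Moving $\exp(p\zeta)$ from $\tilde g$ to $a$ replaces $H$ by $\ker\chi$, which is impossible. So the coefficient of some $t^j$ in $p$, with $j \geq 1$, is not tame, and is thus infinite for almost every $u$.
\end{proof}

Say that a bounded function $\psi$ on $I$ \emph{correlates} with a polynomial map $g$ on $I$ if $\int_I \psi(t) F(t,g(t)\Gamma)\, dt \neq 0$ for some standard continuous $F$. This property is unchanged if $g$ is multiplied on the left by a tame map. It is also unchanged if $G$ is replaced by a rational subgroup containing the values of $g$.

\begin{lemma}\label{nocorr}
Let $g$ be a pointed polynomial map on $S \times I$. For almost every $u$, the function $\phi(u,\cdot)$ does not correlate with $g(u,\cdot)$.
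\end{lemma}

\begin{proof}
By separability we may fix $F$. The function $\phi' := \phi\, F(t,g\Gamma)$ is locally structured and orthogonal to $L^2(\mathcal N)$. We must show that $\psi(u) := \int_I \phi'(u,t)\, dt$ vanishes.

On almost every great circle $S_E$, the function $\psi$ is an $L^2$ limit of functions $\int_I F'(t,g'(u,t)\Gamma')\, dt$. By Lemma \ref{factor} with $N$ trivial, and Lemma \ref{equi}, each of these agrees almost everywhere with a function of the form
$$ \int_I \int_{H/(H \cap \Gamma')} F'(t,a(u,t)z)\ dz\, dt, $$
with $a$ tame. This is a standard continuous function of the angle on $S_E$. So $\psi$ restricts to a standard $L^2$ function on almost every great circle.

Continuity of rotations in $L^2$ and dominated convergence now give $\langle A_\rho \psi,\psi \rangle \to \|\psi\|^2$ as the standard number $\rho$ increases to $1$. By \eqref{funk} and \eqref{gegen}, all the $L^2$ mass of $\psi$ lies in harmonics of standard degree. So $\psi$ is a limit of tame polynomials. A tame polynomial $p(u)$ is $\mathcal N$-measurable, because $t$ and $\xi t p(u) \bmod 1$ are, for all $\xi \in \Q$. Hence $\psi$ is $\mathcal N$-measurable, and $\|\psi\|^2 = \int \phi' \psi = 0$.
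\end{proof}

Suppose that $\phi \neq 0$. Consider the following data:
\begin{itemize}
\item a nilmanifold $G/\Gamma$ and a rational normal subgroup $N$;
\item a pointed polynomial map $g: S \times I \to {}^*G$;
\item pointed polynomial maps $v_u: I \to {}^*N$ of degree at most some standard $D$, depending internally on $u \in S$;
\item an internal set $S_0$ of positive measure such that $\phi(u,\cdot)$ correlates with $g_u := v_u\, g(u,\cdot)$ for all $u \in S_0$.
\end{itemize}
Such data exist with $N=G$ and $g$ trivial. Indeed, $\phi(u,\cdot)$ is a non-zero limit of pointed nilsequences for a set of $u$ of positive measure, and we can select $v_u$ as in the proof of Lemma \ref{decomp}.

Choose the data with $\dim N$ least. Apply Lemma \ref{factor} and replace $G, g, v_u$ by $H$, $a^{-1}g$, $a^{-1} v_u a$, shrinking $S_0$ if necessary. We may then assume the following for almost every $u$:
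\begin{equation}\label{irr}
\chi(g(u,\cdot)) \text{ is not tame if } \chi \neq 0 \text{ is a character of } G \text{ vanishing on } N.
\end{equation}

Let $\Xi$ be the finite-dimensional rational vector space of characters of $N$ that are invariant under conjugation by $G$. For $\eta \in \Xi$, let $q_\eta(u) \in {}^*\R^D$ list the coefficients of $t,\dots,t^D$ in $\eta(v_u(t))$. We refer to the sheets defined by $S_0$ and $q_\eta$ as $\eta$-sheets.

\begin{lemma}\label{cover}
Let $d \geq 2$. Almost surely, almost every $u \in S_0 \cap E_d$ lies in an $\eta$-sheet of $E_d$ for some non-zero $\eta \in \Xi$.
\end{lemma}

\begin{proof}
Fix a typical $E = E_d$. There is a sequence of pointed nilsequences on $S_E \times I$ that converges to $\phi$ in $L^2(\{u\} \times I)$ for almost every $u \in S_E$. For each term $F'(t,g'\Gamma')$ of the sequence, apply Lemma \ref{factor} on $S_E \times I$ to the map $(g,g')$ and the subgroup $N \times \{1\}$ of $G \times G'$. This gives $(g,g') = a\tilde g$, with $\tilde g$ taking values in some $H \supset N \times \{1\}$.

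The group $H$ projects onto $G$. Otherwise some non-zero character $\chi$ of $G$ would vanish on its image, and hence on $N$. Then $\chi \circ g$ would be tame on $S_E \times I$, contrary to \eqref{irr}.

For a typical $u \in S_0 \cap E$, consider the pointed polynomial map
$$ a^{-1} (g_u,g') = a^{-1}(v_u,1) a \cdot \tilde g $$
from $\{u\} \times I$ to ${}^*H$. We claim that it fails the hypothesis of Lemma \ref{equi} for some term of the sequence. Suppose not. Then for each term, the law of $(t,g_u\Gamma,g'\Gamma')$ is invariant under $N \times \{1\}$, since this subgroup of $H$ is normal in $G \times G'$. Let $F$ be continuous on $I \times G/\Gamma$, and let $\bar F$ be its average over the compact $N$-orbits. We obtain
$$ \int_I F(t,g_u\Gamma) F'(t,g'\Gamma')\ dt = \int_I \bar F(t,g\Gamma) F'(t,g'\Gamma')\ dt. $$
Passing to the limit along the sequence, we see that $\phi(u,\cdot)$ correlates with $g(u,\cdot)$. This contradicts Lemma \ref{nocorr} and proves the claim.

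So for some term and some non-zero character $\chi$ of its group $H$, the polynomial $\chi(a^{-1}(g_u,g'))$ is tame on $\{u\} \times I$. Let $\eta$ be the restriction of $\chi$ to $N \times \{1\}$. As $H$ projects onto $G$, we have $\eta \in \Xi$. Therefore
$$ \eta(v_u(t)) + \chi(\tilde g(u,t)) $$
is tame in $t$. By the conclusion of Lemma \ref{factor}, $\eta \neq 0$. Comparing coefficients, $q_\eta(u) - Q(u)$ is finite for a polynomial $Q$ on $S_E$ determined by the term and by $\chi$. Only countably many pairs $(\eta,Q)$ arise. Discarding those whose agreement set is null proves the lemma.
\end{proof}

Let $\Xi_d$ consist of $0$ and those $\eta$ for which $u_1$ lies in an $\eta$-sheet of $E_d$. Almost surely $u_1$ avoids the countably many null intersections of an $\eta$-sheet with an $\eta'$-sheet. Since $q_\eta$ is linear in $\eta$, it follows that $\Xi_d$ is a subspace. By Lemma \ref{generic} these subspaces almost surely decrease with $d$, and by Lemma \ref{cover} they are non-zero when $u_1 \in S_0$. As $\Xi$ is finite-dimensional and countable, some fixed $\eta \neq 0$ lies in all of them with positive probability.

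Apply Proposition \ref{test} to $q_\eta$. We get a polynomial $P$ on $S \times I$, vanishing at $t=0$, such that
$$ p_u(t) := \eta(v_u(t)) - P(u,t) $$
is tame for all $u$ in an internal set $S_1 \subset S_0$ of positive measure. Choose $\zeta \in \log N$ with $\eta(\exp\zeta)=1$. Replace $N$, $g$, $v_u$, $S_0$ by
$$ \ker\eta, \qquad \exp(P\zeta) g, \qquad \exp(-p_u\zeta)\, v_u \exp(-P\zeta), \qquad S_1. $$
The group $\ker\eta$ is rational and normal in $G$, and contains the values of the new $v_u$. The map $g_u$ has only been multiplied on the left by the tame map $\exp(-p_u\zeta)$. So these are admissible data, contradicting the minimality of $\dim N$. Thus $\phi=0$, and Proposition \ref{regularity} is proved.

\section{The counting lemma}\label{count-sec}

It remains to prove Proposition \ref{recurrence}. Given a scale $b$, we abbreviate $y_i^b$ to $y_i$. A \emph{weight} is a function on $V_{m+1}$ of the form
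$$ w(U) = w_0(\psi(Uy_1),\dots,\psi(Uy_k)), $$
where $\psi$ is a finite tuple of tame polynomials on $S$, and $w_0 \geq 0$ is standard, bounded and continuous.

We first determine the polynomial relations between the points $Uy_i$. Let $Y_{\ell,j}$ be an internal orthonormal basis of the harmonics of degree $\ell$. For vectors $c_{\ell,j} \in {}^*\R^k$, \eqref{funk} gives
\begin{equation}\label{gram}
\int_{V_{m+1}} \Big| \sum_{\ell,j,i} (c_{\ell,j})_i Y_{\ell,j}(Uy_i) \Big|^2\ dU = \sum_{\ell,j} c_{\ell,j}^T M_\ell\, c_{\ell,j},
\end{equation}
where $M_\ell := (C_\ell^n(y_i \cdot y_{i'}))_{i,i'}$. The kernel of $M_\ell$ consists of the $c$ with $\sum_i c_i Y(y_i)=0$ for all harmonics $Y$ of degree $\ell$, where we regard $\R^{m+1}$ as a subspace of $\R^n$. Every homogeneous polynomial on $\R^{m+1}$ extends to a homogeneous harmonic polynomial on $\R^{m+2}$. Moreover, the $y_i$ have the same non-zero first coordinate. Hence the kernel is the nonstandard extension of
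$$ K_\ell := \Big\{ c \in \R^k : \sum_i c_i p(x_i) = 0 \text{ for all } p \text{ on } \R^m \text{ of degree at most } \ell \Big\}. $$
The key point is that this space does not depend on $b$. The matrix $\st M_\ell$ is the Gram matrix of the vectors $(\st y_i)^{\otimes\ell}$, and so has the same kernel. Therefore
\begin{equation}\label{comparable}
C^{-1} \operatorname{dist}(c,K_\ell)^2 \leq c^T M_\ell c \leq C \operatorname{dist}(c,K_\ell)^2
\end{equation}
for a standard $C$ depending on $X$, $\ell$ and $b$.

\begin{lemma}[Counting lemma]\label{count}
Let $\phi = F(g\Gamma)$ be a nilsequence on $S$ with $0 \leq F \leq 1$. There are tame maps $a_1,\dots,a_k: S \to {}^*G$ and a standard continuous $\Theta: G^k \to [0,1]$ such that, for every scale $b$ and every weight $w$,
$$ \int w(U) \prod_{i=1}^k \phi(Uy_i)\ dU = \int w(U)\, \Theta(a_1(Uy_1),\dots,a_k(Uy_k))\ dU. $$
\end{lemma}

\begin{proof}
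Let $H$ be a rational subgroup of $G^k$, with Lie algebra $\mathfrak h \subset \mathfrak g^k$. Let $\mathcal G_H$ be the group of tuples $(g_i)$ of polynomial maps on $S$ with $(g_i(Uy_i))_i \in {}^*H$ for all $U$. Expand
$$ (\log g_i)_i = \sum_{\ell,j} \xi_{\ell,j} Y_{\ell,j}, \qquad \xi_{\ell,j} \in {}^*\mathfrak g^k. $$
By \eqref{gram}, the tuple lies in $\mathcal G_H$ exactly when each $\xi_{\ell,j}$ lies in the extension of
$$ \mathfrak h_\ell := \{ \xi \in \mathfrak g^k : (\lambda_i(\xi_i))_i \in K_\ell \text{ for all functionals } (\lambda_i)_i \text{ annihilating } \mathfrak h \}. $$
So $\mathcal G_H$ does not depend on $b$.

Choose $H$ of least dimension such that $g\Gamma = a_i g_i \Gamma$ for all $i$, with $a_i$ tame and $(g_i) \in \mathcal G_H$. We claim that for every scale $b$ and every non-zero character $\chi$ of $H$, the function
$$ p(U) := \chi((g_i(Uy_i))_i) $$
has infinite variance. Extending $d\chi$ to a functional $(\chi_i)_i$ on $\mathfrak g^k$, we have $p(U) = \sum_i \chi_i(\log g_i(Uy_i))$.

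Suppose that the variance is finite. After multiplying $(g_i)$ on the right by an element of ${}^*(H \cap \Gamma^k)$, the mean of $p$ is finite too. Let $H' = \ker\chi$. The linear map $\xi \mapsto (\chi_i(\xi_i))_i \bmod K_\ell$ on $\mathfrak h_\ell$ has kernel $\mathfrak h'_\ell$. Let $\pi_\ell$ be a standard projection of $\mathfrak h_\ell$ with this kernel. By \eqref{gram} and \eqref{comparable}, the sum $\sum_{\ell,j} |\pi_\ell \xi_{\ell,j}|^2$ is finite. So
$$ (\log a'_i)_i := \sum_{\ell,j} (\pi_\ell \xi_{\ell,j}) Y_{\ell,j} $$
defines a tame tuple in $\mathcal G_H$, and $\chi((a'_i(Uy_i))_i) = p(U)$ identically. Then $((a'_i)^{-1} g_i) \in \mathcal G_{H'}$, contradicting the choice of $H$. This proves the claim.

Fix $b$. Take a random frame $(U,U') \in V_{2m+2}$, and put $U_\theta := U\cos\theta + U'\sin\theta$. Each $U_\theta$ is uniformly distributed in $V_{m+1}$. Let $\tilde p$ be $p$ normalised to have mean zero and variance one. Projecting its coefficient vectors onto the spaces $K_\ell^\perp$ and using \eqref{comparable}, we can write $\tilde p(U) = \sum_i p_i(Uy_i)$ with $p_i$ tame and of mean zero. By \eqref{funk} and \eqref{gegen} at $\rho=0$, the norm of $\tilde p(U) - \tilde p(U')$ has standard part $\sqrt 2$. So by Lemma \ref{anti}(i), $p(U)-p(U')$ is almost surely infinite.

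Hence Lemma \ref{equi} almost surely applies to the curve $\theta \mapsto (g_i(U_\theta y_i))_i$ in $H$. Also $w(U_\theta)$ and $a_i(U_\theta y_i)$ are almost surely standard continuous functions of $\theta$, up to infinitesimals. Integrating in $\theta$ and then in $(U,U')$ gives the lemma, with
\[ \Theta(\alpha_1,\dots,\alpha_k) := \int_{H/(H \cap \Gamma^k)} \prod_{i=1}^k F(\alpha_i z_i)\ dz. \qedhere \]
\end{proof}

Write $\Theta_0(u) := \Theta(a_1(u),\dots,a_k(u))$. Since $\Theta$ and the $a_i$ do not depend on $b$, we can estimate $\Theta_0$ by looking at small scales.

\begin{lemma}\label{small}
If $\int \phi \geq \delta > 0$, then $\int \Theta_0 \geq c_0$, where $c_0>0$ depends only on $\delta$ and $k$.
\end{lemma}

\begin{proof}
For tame $p$, \eqref{funk} shows that $p(Uy_i^b) - p(Uy_1^b) \to 0$ in $L^2$ as the standard scale $b$ tends to zero. So Lemma \ref{count} with $w=1$ gives $\Lambda^b(\phi) \to \int \Theta_0$.

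By the density Hales--Jewett theorem \cite{fk}, there is $R = R(\delta,k)$ such that every subset of $\{1,\dots,k\}^R$ of density at least $\delta/4$ contains a combinatorial line. For small $b$, send the word $(i_1,\dots,i_R)$ to
$$ U(\sqrt{1-Rb^2}, bx_{i_1},\dots,bx_{i_R}) \in S, $$
with $U \in V_{Rm+1}$ random. The set $\{\phi \geq \delta/2\}$ has measure at least $\delta/2$. So with probability at least $\delta/4$ it contains the images of a proportion $\delta/4$ of the words, and hence the image of a line. There are at most $(k+1)^R$ lines. The image of a line with $j$ variable coordinates has the same Gram matrix as $(y_i^{b\sqrt j})_i$. Therefore
$$ \max_{1 \leq j \leq R} \Lambda^{b\sqrt j}(\phi) \geq c_0 := (\delta/2)^k (\delta/4) (k+1)^{-R}. $$
Now let $b \to 0$.
\end{proof}

To use this at a prescribed scale, we restrict to copies of $bX$ on which the $a_i$ are almost constant. As in the proof of Szemer\'edi's theorem in \cite{gt-reg}, we must do so without concentrating the distribution of any single vertex. We reduce to Gaussian variables, in the spirit of the polynomial regularity lemma of De and Servedio \cite{ds} and of the representation of rotatable arrays in \cite{kallenberg}.

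\begin{lemma}\label{weight}
Let $\psi$ be a finite tuple of tame polynomials on $S$, let $b$ be a scale, and let $\eps>0$. There is a weight $w$ such that
\begin{enumerate}
\item[(i)] $\int w \geq 1-\eps$;
\item[(ii)] $\int w(U) f(Uy_i)\, dU \leq \int f$ for all $i$ and all bounded measurable $f \geq 0$;
\item[(iii)] the integral of $w$ over the set where $\max_i |\psi(Uy_i) - \psi(Uy_1)| > \eps$ is at most $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
The tame harmonics of degree $\ell \geq 1$, modulo those of infinitesimal norm, form a Hilbert space. Call an element \emph{primitive} if it is orthogonal to $(pp')_\ell$ whenever $p,p'$ are tame harmonics whose degrees are positive and sum to $\ell$. Note that $(pp')_\ell$ differs from $pp'$ by a tame polynomial of lower degree. By orthogonal decomposition and induction on the degree, every tame polynomial is therefore measurable with respect to the primitives. So we can find orthonormal primitives $Y = (Y_1,\dots,Y_J)$, of degrees $\ell_j$, and a bounded uniformly continuous $\Psi$, such that
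\begin{equation}\label{approx}
\sigma(|\psi - \Psi(Y)| > \eps/3) \leq \eps/(2k).
\end{equation}

We claim that for any finite family of unit vectors $v_i \in {}^*\R^d$ and random $U \in V_d$, the variables $\st Y_j(Uv_i)$ are jointly Gaussian and centred, with
\begin{equation}\label{cov}
\E\, Y_j(Uv_i) Y_{j'}(Uv_{i'}) = 1_{j=j'} \st(v_i \cdot v_{i'})^{\ell_j}.
\end{equation}
The covariances come from \eqref{funk}. By \eqref{gauss} we may replace $U$ by the Gaussian matrix $W$. Write $Y_j(z/\sqrt n) = \langle T, z^{\otimes\ell} \rangle$, where $\ell = \ell_j$ and $T$ is a symmetric traceless tensor of finite norm. Then $Y_j(Wv_i)$ lies in the $\ell$th Wiener chaos, with kernel $T \otimes v_i^{\otimes\ell}$.

For $0<r<\ell$, view $T$ as a matrix $T_r$ with $r$ row indices and $\ell-r$ column indices. Its singular vectors $T',T''$ for a non-zero singular value are symmetric and traceless, so they define tame harmonics in the same way. For a standard Gaussian vector $z$,
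$$ \E \langle T,z^{\otimes\ell} \rangle \langle T',z^{\otimes r} \rangle \langle T'',z^{\otimes(\ell-r)} \rangle = \ell!\, \langle T, T' \otimes T'' \rangle. $$
By homogeneity and primitivity the left-hand side is infinitesimal. So $T_r$ has infinitesimal operator norm, and the contraction $T_r T_r^*$ has infinitesimal Hilbert--Schmidt norm. The fourth moment theorems of Nualart--Peccati and Peccati--Tudor \cite[Theorems 5.2.7 and 6.2.3]{np} state that a sequence of vectors with components in fixed Wiener chaoses is asymptotically Gaussian, provided that the covariances converge and these contractions tend to zero. The claim follows.

For $0<\tau \leq 1$, let $\gamma_\tau$ be the law of a centred Gaussian tuple $(z_1,\dots,z_k) \in (\R^J)^k$ in which the $J$ coordinates are independent, and the $j$th coordinates have covariance matrix
$$ (1-\tau) \mathbf 1 \mathbf 1^T + \tau \st M_{\ell_j}, \qquad \mathbf 1 := (1,\dots,1)^T. $$
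By \eqref{cov}, $(Y(Uy_i))_i$ has law $\gamma_1$. For every $\tau$, each $z_i$ is a standard Gaussian vector. Since $K_\ell \perp \mathbf 1$, all the $\gamma_\tau$ are supported on the same linear subspace, on which the density $d\gamma_\tau/d\gamma_1$ is continuous.

Choose $\tau$ so small that $\max_i |\Psi(z_i) - \Psi(z_1)| \leq \eps/3$ outside a set of $\gamma_\tau$-measure $\eps/2$. Let $w_0 := \min(d\gamma_\tau/d\gamma_1, C)$, extended to $(\R^J)^k$ by orthogonal projection, and let $w(U) := w_0((Y(Uy_i))_i)$. Then (i) holds if $C$ is large, and (iii) follows from (ii) and \eqref{approx}.

To prove (ii), fix $i$. Let $\bar w(u)$ be the average of $w$ over the frames with $Uy_i = u$. Let $w_i(z)$ be the conditional expectation of $w_0$ under $\gamma_1$, given $z_i = z$. This function is continuous. It is at most $1$, because $z_i$ has the same law under $\gamma_\tau$ and $\gamma_1$.

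Take $u \in S$ at random, and then two conditionally independent frames $U,U'$ with $Uy_i = U'y_i = u$. Almost surely $Uy_r \cdot U'y_{r'}$ is infinitesimally close to $(y_r \cdot y_i)(y_{r'} \cdot y_i)$ for all $r,r'$. Conditioned on their Gram matrix, these vectors are a random rotation of a fixed tuple. So \eqref{cov} shows that $(Y(Uy_r))_r$ and $(Y(U'y_r))_r$ are conditionally independent given $Y(u)$. Hence
$$ \int \bar w^2 = \E\, w(U) w(U') = \int w_i(Y)^2 = \int \bar w\, w_i(Y). $$
It follows that $\bar w = w_i(Y) \leq 1$ almost everywhere, which is (ii).
\end{proof}

We can now prove Proposition \ref{recurrence}. Write $\int h = 2\delta$, and take $c_0$ from Lemma \ref{small}. Choose a nilsequence $\phi = F(g\Gamma)$ with $0 \leq F \leq 1$ and
$$ \|h-\phi\|_{L^1} \leq \min(\delta, c_0/(2k)). $$
Apply Lemma \ref{count} to $\phi$, and then Lemma \ref{weight} to $\psi = (\log a_1,\dots,\log a_k)$. By property (ii) and the counting lemma,
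$$ \int w \prod_i h(Uy_i)\ dU \geq \int w\, \Theta(a_1(Uy_1),\dots,a_k(Uy_k))\ dU - c_0/2. $$
By (ii) again, the integral of $w$ over $\{|\psi(Uy_1)| > R\}$ is at most $\|\psi\|^2/R^2$, whatever the value of $\eps$. So by (iii) and the continuity of $\Theta$, the integral on the right equals $\int w\, \Theta_0(Uy_1)\, dU + o_{\eps \to 0}(1)$. Finally, (i), (ii) and Lemma \ref{small} give
$$ \int w\, \Theta_0(Uy_1)\ dU \geq 1 - \eps - \int (1-\Theta_0) \geq c_0 - \eps. $$
Thus $\int w \prod_i h(Uy_i)\, dU > 0$ when $\eps$ is small. As $w$ is bounded, $\Lambda^b(h)>0$. This proves Proposition \ref{recurrence}, and with it Theorems \ref{main-2} and \ref{main}.

\begin{remark}
The argument gives no explicit value for $n_0$. In particular it does not decide whether the density of a set avoiding $X$ must decay exponentially in $n$, as it does for simplices \cite{fr}. It also does not give the corresponding theorem for dense subsets of a fixed sphere, since Section \ref{slice-sec} relies on translations and yields structure only on almost every sphere in $\R^n$.
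\end{remark}

\end{document}
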